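\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vb}{\langle v\rangle}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CX}{\mathcal{X}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Ideal MHD from the Vlasov--Maxwell--Landau system]{Small Knudsen limit to ideal magnetohydrodynamics for the Vlasov--Maxwell--Landau system}
\author{Claude}
\date{Autonomous unpublished manuscript}

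\begin{abstract}
We derive ideal compressible magnetohydrodynamics (MHD) from the kinetic description of a fully ionized plasma. The starting point is the three-dimensional Vlasov--Maxwell--Landau system with Coulomb collisions, for any number of species with arbitrary masses and charges. The mean free path and the Larmor radius are of order $\ep$, and the Debye length and the inverse speed of light vanish with $\ep$. We prove that every smooth periodic MHD flow with positive density and temperature is the limit of nonnegative classical solutions with prepared data, on any compact time interval on which the flow is smooth. Nothing is assumed to be small about the flow. The rate is $\ep$ in the uniform norm, and it is optimal whenever the flow carries a current. We also obtain the first correction to the law of perfect conductivity. The proof combines a Hilbert expansion with a linear stability estimate that withstands the singular Lorentz force and the degeneracy of the electric energy.
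\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A fully ionized plasma has two standard descriptions. At the kinetic level, the particles obey the Landau equation with the Lorentz force, coupled to Maxwell's equations. At the macroscopic level, the plasma is a neutral, perfectly conducting fluid governed by ideal MHD. The kinetic equations are well understood near a global Maxwellian, through the work of Guo \cite{G1,G2}, Strain--Guo \cite{SG} and Duan \cite{Du}. The passage from the first description to the second is classical in physics, see Braginskii \cite{Br}, but as a formal computation. For the Landau equation without fields, the fluid limit was proved by Duan, Yang and Yu \cite{DYY1} for rarefaction waves, and later for smooth flows \cite{DYY2,LLXZ1}. Here we restore the electromagnetic field, at the strength that it has in MHD, and prove the limit.

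\subsection{Problem}
Consider finitely many species $s$, with masses $m_s>0$ and charges $q_s\neq0$ of both signs. We write $F=(F_s)$, $m=(m_s)$ and $q=(q_s)$. Products of such families are taken componentwise, and $\la f,g\ra=\sum_s\int_{\R^3}f_sg_s\,dv$. With $x\in\T^3$, $v\in\R^3$ and $D=\partial_t+v\cdot\nabla_x$, the Vlasov--Maxwell--Landau system reads
\begin{equation}\label{VL}
DF+\frac{q}{\ep m}(E+v\times B)\cdot\nabla_vF=\frac1\ep Q(F,F),
\end{equation}
\begin{equation}\label{Max}
\begin{aligned}
\ep\,\partial_tE-\nabla\times B&=-\frac1\ep\la qv,F\ra,&\qquad \ep\,\nabla\cdot E&=\frac1\ep\la q,F\ra,\\
\partial_tB+\nabla\times E&=0,&\nabla\cdot B&=0 .
\end{aligned}
\end{equation}
The Coulomb collision operator is
\begin{equation}\label{Q}
Q(f,g)_s=\sum_r\frac{q_s^2q_r^2}{m_s}\nabla_v\cdot\Big\{\frac1{m_s}\sa[f_r]\nabla_vg_s-\frac1{m_r}\sd[f_r]\,g_s\Big\},
\end{equation}
where
\[
\sa[f]=\phi*f,\qquad \phi(z)=\frac1{|z|}\Big(I-\frac{z\otimes z}{|z|^2}\Big),\qquad \sd[f]=\nabla_v\cdot\sa[f]=-\frac{2z}{|z|^3}*f .
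\]
The Landau equation of \cite{DYY1} is the special case of two species with equal masses, opposite charges, equal distributions and no field.

In these units the thermal speed and the ratio of thermal to magnetic pressure are of order one. The mean free path, the Larmor radius and the inertial length are of order $\ep$. The speed of light is $\ep^{-1/2}$, and the Debye length is of order $\ep^{3/2}$. The expected limit is the ideal MHD system
\begin{equation}\label{MHD}
\begin{cases}
\partial_tn_s+\nabla\cdot(n_su)=0,\qquad \sum_sq_sn_s=0,\\
\rho(\partial_tu+u\cdot\nabla u)+\nabla(n\theta)=(\nabla\times H)\times H,\\
\partial_t\theta+u\cdot\nabla\theta+\frac23\theta\,\nabla\cdot u=0,\\
\partial_tH=\nabla\times(u\times H),\qquad\nabla\cdot H=0,
\end{cases}
\end{equation}
with $\rho=\sum_sm_sn_s$ and $n=\sum_sn_s$. The fields $(\rho,u,n\theta,H)$ solve the usual ideal MHD equations with adiabatic exponent $\frac53$. Conversely, every solution of those equations with positive density and pressure arises in this way, with $n_s$ proportional to $\rho$.

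Throughout the paper we fix a solution $U=(n_s,u,\theta,H)\in C^\infty([0,T]\times\T^3)$ of \eqref{MHD} with $n_s>0$ and $\theta>0$.

\subsection{Macro-micro decomposition}
Put $w=v-u$ and
\[
M_s=n_s\Big(\frac{m_s}{2\pi\theta}\Big)^{3/2}\exp\Big(-\frac{m_s|w|^2}{2\theta}\Big).
\]
The space $\CI$ of collision invariants consists of the families
\begin{equation}\label{psi}
\psi_s=z_s+m_s\,\beta\cdot w+\zeta\,\frac{m_s|w|^2-3\theta}{2},\qquad z_s,\zeta\in\R,\quad\beta\in\R^3 .
\end{equation}
A function $g$ is \emph{microscopic} if $\la g,\psi\ra=0$ for all $\psi\in\CI$. As in \cite{LYY}, every $h$ splits uniquely as $h=M\psi+g$ with $\psi\in\CI$ and $g$ microscopic. We introduce the operators
\[
Lg=Q(M,g)+Q(g,M),\qquad\Omega g=\frac qm(w\times H)\cdot\nabla_vg,\qquad\CT=\Omega-L .
\]
The functions $Q(F,F)$ and $Lg$ are microscopic, and $L(M\psi)=0$ for $\psi\in\CI$. Moreover,
\begin{equation}\label{Ompsi}
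\Omega(M\psi)=-(\beta\times H)\cdot qwM,\qquad\la qwM,\psi\ra=0 .
\end{equation}
The second identity uses the neutrality condition $\sum_sq_sn_s=0$. Finally, $\CX$ is the direct sum of $\CI$ and the span of the three components of $qw$.

\subsection{The MHD flow and its kinetic approximation}
Let $\CC$ be the space of smooth $g(t,x,v)$ such that every derivative of $g_s$ is $O(M_s^p)$ for every $p<1$, uniformly in $(t,x)$.

\begin{proposition}\label{prop.app}
For every integer $\ell\geq1$ and $0<\ep\leq1$ there is a smooth solution $(F^a,E^a,B^a)$ on $[0,T]$ of Maxwell's equations \eqref{Max} such that
\[
DF^a+\frac{q}{\ep m}(E^a+v\times B^a)\cdot\nabla_vF^a=\frac1\ep Q(F^a,F^a)+\ep^\ell\mathcal R,\qquad F^a=M+\ep F^1 .
\]
Here $\mathcal R$ and $F^1$ are bounded in $\CC$ uniformly in $\ep$, and $(E^a+u\times H,\,B^a-H)=O(\ep)$ in every $C^k$.
\end{proposition}

The first step of the construction produces the unique pair $(G_1,\hat E_1)$, with $G_1\in\CC$ microscopic and $\hat E_1(t,x)\in\R^3$, that solves
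\begin{equation}\label{Brag}
\CT G_1-\frac1\theta\hat E_1\cdot qwM=-DM,\qquad\la qv,G_1\ra=\nabla\times H .
\end{equation}
This is the linear problem in velocity from which transport coefficients of a magnetized plasma are computed, cf.~\cite{Br}.

\subsection{Main result}
Set $\lambda_*=\min_sm_s/(8\max\theta)$ and
\[
\|F\|_{k,\lambda}^2=\sum_{|\alpha|\leq k}\sum_s\iint|\partial^\alpha_{x,v}F_s|^2e^{\lambda|v|^2}\,dv\,dx .
\]
We call $(F,E,B)$ \emph{admissible} if it is smooth, $F\geq0$, each species has positive density, the two divergence constraints in \eqref{Max} hold, and $\|F\|_{k,\lambda}<\infty$ for all $k$ and all $\lambda<2\lambda_*$. A \emph{solution} is a smooth solution of \eqref{VL}--\eqref{Max} that is admissible at each time, with these norms locally bounded in time.

\begin{theorem}\label{thm}
Let $U$ be any smooth solution of \eqref{MHD} on $[0,T]\times\T^3$ with $n_s,\theta>0$. Let $\ell\geq66$, and let $(F^a,E^a,B^a)$ be given by Proposition \ref{prop.app}. There are constants $\ep_0,C,c>0$ such that the following holds for $0<\ep\leq\ep_0$.
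\begin{itemize}
\item[(a)] There exist admissible data satisfying
\begin{equation}\label{data}
\|F_{\rm in}-F^a(0)\|_{5,\lambda_*}+\|(E_{\rm in},B_{\rm in})-(E^a,B^a)(0)\|_{H^5}\leq\ep^\ell .
\end{equation}
For all such data, \eqref{VL}--\eqref{Max} has a unique solution on $[0,T]$, and
\begin{equation}\label{stab}
\sup_{0\leq t\leq T}\big\{\|F-F^a\|_{5,c}+\|(E-E^a,B-B^a)\|_{H^5}\big\}\leq C\ep^{\ell-63}.
\end{equation}
\item[(b)] For all $(t,x,v)\in[0,T]\times\T^3\times\R^3$,
\begin{equation}\label{rate}
|F-M|\leq C\ep\,e^{-c|v|^2},\qquad|B-H|+|E+u\times H|\leq C\ep .
\end{equation}
\item[(c)] Let $u^\ep=\la mv,F\ra/\la m,F\ra$. Neutrality, Amp\`ere's law and a generalized Ohm's law hold in the form
\begin{equation}\label{Ohm}
|\la q,F\ra|+|\la qv,F\ra-\ep\,\nabla\times H|+|E+u^\ep\times B-\ep\hat E_1|\leq C\ep^2 .
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}
No smallness is required of the velocity, of the magnetic field, or of the variations of density and temperature. The magnetic field may vanish. Since $\la qv,M\ra=0$, estimate \eqref{Ohm} shows that the rate in \eqref{rate} is optimal whenever $\nabla\times H\not\equiv0$.
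\end{remark}

\begin{remark}
The theorem has the same scope as Caflisch's theorem \cite{Ca} for a neutral gas. The flow is smooth and the data are prepared. We do not treat initial layers or shocks, and the constants are not uniform as a mass ratio tends to zero. We have made no attempt to reduce the exponent $66$.
\end{remark}

\begin{remark}
Centered rarefaction waves can be reached by approximation. Let $U(\xi)$, $\xi_-\leq\xi\leq\xi_+$, be a smooth integral curve of a genuinely nonlinear magnetosonic field in the direction $x_1$, parametrized by its speed, with $n_s,\theta>0$. Then $U(\xi(t,x_1))$ solves \eqref{MHD} whenever $\xi$ is a smooth solution of the Burgers equation. Take periodic data for $\xi$ that jump from $\xi_-$ up to $\xi_+$ at one point and elsewhere are smooth, with slopes bounded below by a constant larger than $-1/T$. Their mollifications generate smooth flows on $[0,T]$, which converge uniformly for $t\geq l>0$. Apply Theorem \ref{thm} to each of them, and let the mollification scale tend to zero slowly enough with $\ep$. The resulting kinetic solutions converge, uniformly for $t\geq l$, to a flow containing a centered rarefaction wave of arbitrary strength. Unlike \cite{DYY1}, this argument gives no rate.
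\end{remark}

\subsection{Relevant literature}
The compressible Euler limit of the Boltzmann equation goes back to Nishida \cite{Ni} and Caflisch \cite{Ca}; see \cite{CKK} for recent progress on Riemann solutions with shocks. For the Landau equation without fields we refer to \cite{DYY1,DYY2,LLXZ1}, and to \cite{ABN} for shock profiles.

The works closest to ours include self-consistent fields. Guo--Jang \cite{GJ} derived the Euler--Poisson system, and Duan--Yang--Yu \cite{DYY3} derived the Euler--Maxwell system from the Vlasov--Maxwell--Boltzmann system. For Coulomb collisions, Euler--Maxwell limits were obtained by Lei--Liu--Xiao--Zhao \cite{LLXZ1,LLXZ2} and, in the relativistic case, by Ouyang--Wu--Xiao \cite{OWX}. In these limits the Lorentz force is of order one and the electric field remains an independent unknown. In \eqref{VL} the Lorentz force is as singular as the collisions. This is what forces $E=-u\times H$, so that the magnetic field is carried by the fluid.

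Compressible MHD systems were derived formally from two-species kinetic equations by Jang--Masmoudi \cite{JM}. Ohm's law has been justified in incompressible viscous regimes near a global Maxwellian, see Ars\'enio--Saint-Raymond \cite{AS} and Jiang--Luo \cite{JL}. Kawashima--Shizuta \cite{KS} obtained MHD from a fluid model in which Ohm's law is postulated. We are not aware of an earlier rigorous derivation of ideal compressible MHD from a collisional kinetic equation.

\subsection{Main strategy of the proof}
The expansion can be carried to any order. We can therefore afford a loss of a fixed power of $\ep$ in the stability estimate, but not a growth rate that diverges as $\ep\to0$. There are three sources of such growth.

The first is the fast particles. In the natural space $L^2(M^{-1})$, transport produces the term $|v|^3\nabla\theta$, while Coulomb collisions dissipate only at the rate $\ep^{-1}\vb^{-1}$. We use instead the weight
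\[
N=M+\ep^3e^{-\lambda(t)|v-u|^2}.
\]
It is a function of $|v-u|$, so the singular rotation $\ep^{-1}\Omega$ stays skew-symmetric. It differs from $M$ so little that the cancellations in the fluid modes survive, and it reduces the cubic term to a size that the collisions absorb. This single weight takes the place of the splittings in \cite{Ca,CM}. The use of a decreasing exponent $\lambda(t)$ to gain velocity weights is standard, see for instance \cite{HST}.

The second is the coupling of size $\ep^{-1}$ between particles and fields. We multiply the kinetic energy functional by $\theta$, as in the ballistic free energy of \cite{FN}. The coupling then becomes the time derivative of the field energy, up to Maxwell stresses tested against $\nabla u$.

The third is Joule heating. The energy controls only $\ep^{1/2}e$, where $e$ is the perturbation of the electric field. Yet the product of $e\cdot\nabla\times H$ and the temperature perturbation appears with a coefficient of order one. At frequencies below $\ep^{-1}$ we eliminate $e$ by the equation for the current, which is a dynamical form of Ohm's law. At higher frequencies the temperature is damped at the rate $\ep^{-1}$. We recover this damping with compensating functionals in the manner of \cite{Ka,DMS}.

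\subsection{Organization of the paper}
Section \ref{sec.2} constructs the approximate solution and introduces the equation for the remainder. Section \ref{sec.3} contains the linear estimate and the estimates on derivatives. Theorem \ref{thm} is proved in Section \ref{sec.4}. The appendix treats the collision operator, the linear problem in velocity, and local existence.

\section{Reformulation of the problem}\label{sec.2}

\subsection{Expansion and reformulation}
\begin{proof}[Proof of Proposition \ref{prop.app}]
Write $\mathcal W(U)=(M,-u\times H,H)$. We look for a formal series $\sum_k\ep^k(F_k,E_k,B_k)$ whose first term is $\mathcal W(U)$. Terms with negative index are zero. The equations at order $k$ are
\begin{gather}
\sum_{i+j=k}\Big\{\frac qm(E_i+v\times B_i)\cdot\nabla_vF_j-Q(F_i,F_j)\Big\}=-DF_{k-1},\label{Kk}\\
\la qv,F_k\ra=\nabla\times B_{k-1}-\partial_tE_{k-2},\qquad\la q,F_k\ra=\nabla\cdot E_{k-2},\label{Ak}\\
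\partial_tB_k+\nabla\times E_k=0,\qquad\nabla\cdot B_k=0 .\label{Fk}
\end{gather}
At order $k$ we also require the coefficient of $\ep^k$ to vanish in the balance laws
\begin{equation}\label{bal}
\begin{cases}
\partial_t\int F_s\,dv+\nabla\cdot\int vF_s\,dv=0,\\
\partial_t\la mv,F\ra+\nabla\cdot\la mv\otimes v,F\ra=\ep(\nabla\cdot E)E+(\nabla\times B-\ep\partial_tE)\times B,\\
\partial_t\la\frac m2|v|^2,F\ra+\nabla\cdot\la\frac m2|v|^2v,F\ra=(\nabla\times B-\ep\partial_tE)\cdot E .
\end{cases}
\end{equation}
These are the moments of \eqref{VL} against $\CI$, with the charge and the current replaced by their values from \eqref{Max}. At order zero, all the requirements follow from \eqref{MHD}.

Let $k\geq1$, and suppose that the lower orders have been constructed, with $F_i\in\CC$. We set
\[
(F_k,E_k,B_k)=d\mathcal W(U)U_k+(G_k,\hat E_k,0),\qquad U_k=(n_{s,k},u_k,\theta_k,B_k),
\]
and require that $\nu_k:=\sum_sq_sn_{s,k}$ vanish. For any state $U'$, the triple $\mathcal W(U')$ annihilates the Lorentz and collision terms. If $U'$ is neutral, it also has no charge and no current. Hence $U_k$ drops out of \eqref{Kk} and \eqref{Ak}. Equation \eqref{Kk} becomes
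\begin{equation}\label{cellk}
\CT G_k-\frac1\theta\hat E_k\cdot qwM=R_k,
\end{equation}
where $R_k\in\CC$ is determined by the lower orders, and \eqref{Ak} prescribes $\la q,G_k\ra$ and $\la qv,G_k\ra$. We further require $G_k$ to be orthogonal to a fixed complement of $q$ in $\CI$. All the moments of $G_k$ against $\CX$ are then prescribed.

Lemma \ref{lem.cell} gives $G_k\in\CC$ with these moments and with $\CT G_k-R_k\in M\CX$. For a unique $\hat E_k$, equation \eqref{cellk} thus holds up to an error $M\psi$ with $\psi\in\CI$. Since \eqref{Ak} holds through order $k$, the moments of this error against $\CI$ are the coefficients of $\ep^{k-1}$ in \eqref{bal}. They vanish by the induction hypothesis, so $\psi=0$. For $k=1$, the function $G_1$ is microscopic and we obtain \eqref{Brag}.

It remains to choose $U_k$. The coefficient of $\ep^k$ in \eqref{bal}, together with the first equation in \eqref{Fk}, is equivalent to the linearization of \eqref{MHD} at $U$ with a known smooth source. The source in the induction equation is $-\nabla\times\hat E_k$. Add $u\,\nabla\cdot B_k$ to the left side of that equation. The system is then symmetric hyperbolic, with symmetrizer $\operatorname{diag}(\theta/n_s,\ \rho I,\ 3n/(2\theta),\ I)$. Let $U_k$ be its smooth solution on $[0,T]$ with zero initial data.

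Both $\nabla\cdot B_k$ and $\nu_k$ solve $\partial_ty+\nabla\cdot(uy)=0$. For the first, take the divergence of the induction equation. For the second, sum the mass equations with the weights $q_s$, and use that the right sides of \eqref{Ak} satisfy the law of conservation of charge. Hence both vanish, and the induction is complete.

Truncate the series after order $\ell$. The equations \eqref{Fk} then hold exactly, and the charge and the current are wrong by $O(\ep^{\ell+1})$. We correct them by adding $\ep^{\ell+1}M\chi$ to the distribution function, with $\chi\in\CX$ smooth and bounded uniformly in $\ep$. The resulting triple has the stated properties.
\end{proof}

Maxwell's equations for the approximate solution give
\begin{equation}\label{F1}
\la q,F^1\ra=O(\ep),\qquad\la qw,F^1\ra=\nabla\times H+O(\ep).
\end{equation}
For a solution $(F,E,B)$, put $(h,e,b)=(F-F^a,E-E^a,B-B^a)$. This triple solves \eqref{Max} and
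\begin{equation}\label{rem}
\mathbb L(h,e,b)=-\ep^\ell\mathcal R,
\end{equation}
where
\begin{align*}
\mathbb L(h,e,b)={}&Dh+\frac q{\ep m}(E+v\times B)\cdot\nabla_vh+\frac q{\ep m}(e+v\times b)\cdot\nabla_vF^a\\
&-\frac1\ep Q(F,h)-\frac1\ep Q(h,F^a).
\end{align*}
We regard $\mathbb L$ as a linear operator whose coefficients contain the solution $(F,E,B)$.

\subsection{Notations and norms}
Constants may depend on $U$, $T$, $\ell$, the masses and the charges, but not on $\ep$. Let $\vb=(1+|v|^2)^{1/2}$. For $\xi\in\R^3$ set
\[
[\xi]^2=\vb^{-3}\big(|\xi|^2+|\xi\times v|^2\big).
\]
A positive smooth weight $N=(N_s)$ is \emph{tempered} if
\[
[\nabla_v\ln N_s]^2\leq C\vb^{-1},\qquad N_s\leq Ce^{-|v|^2/C}.
\]
Gaussians are tempered. So are their sums, because $\nabla\ln(N+N')$ is a convex combination of $\nabla\ln N$ and $\nabla\ln N'$. With summation over species understood, define
\begin{gather*}
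|g|_N^2=\int\frac{g^2}N\,dv,\qquad|g|_{\sigma,N}^2=\int\frac{[\nabla_vg]^2+\vb^{-1}g^2}N\,dv,\qquad|g|_*^2=\int\vb^{10}g^2\,dv,\\
I_N(\varphi)=\int N\big([\nabla_v\varphi]^2+\vb^{-1}\varphi^2\big)\,dv,\qquad|S|_{-,N}=\sup_\varphi\frac{|\la S,\varphi\ra|}{I_N(\varphi)^{1/2}}.
\end{gather*}
For a tempered weight, $I_N(g/N)\approx|g|^2_{\sigma,N}$. Also, $|g|_*$ and each polynomial moment of $g$ are bounded by $C\min\{|g|_N,|g|_{\sigma,N}\}$. When $N=e^{-\lambda|v|^2}$ we write $\lambda$ in place of $N$ in the subscripts. For every $k$,
\begin{equation}\label{gap}
|S|_{-,\lambda}\leq|\vb^{1/2}S|_\lambda,\qquad|\vb^kg|_\lambda+|\vb^k\nabla_vg|_\lambda\leq C|g|_{\sigma,2\lambda}.
\end{equation}
Double bars denote the $L^2(\T^3)$ norms of these quantities, and $(\cdot,\cdot)$ is the inner product of $L^2(\T^3)$.

\section{A priori estimates}\label{sec.3}

In this section $(F,E,B)$ is a solution on $[0,t_1]$, with $t_1\leq T$, such that
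\begin{equation}\label{coef}
|F-M|_*+|E+u\times H|+|B-H|\leq C_0\ep\qquad\text{on }[0,t_1]\times\T^3 .
\end{equation}
The constant $C_0$ will be fixed in Subsection \ref{sec3.2}, in terms of the approximate solution.

\subsection{Lower order energy estimates}
The following estimate is the core of the paper.

\begin{proposition}\label{prop.lin}
For every $\lambda\in(0,\lambda_*]$ there is $\lambda'\in(0,\lambda)$ such that the following holds for small $\ep$. Let $(h,e,b)$ be any smooth solution of \eqref{Max} and of $\mathbb L(h,e,b)=S$ on $[0,t_1]$, with $\|h\|_{k,\nu}$ bounded in time for all $k$ and all $\nu<2\lambda_*$. Then
\begin{equation}\label{lin}
\begin{aligned}
&\sup_{[0,t_1]}\big\{\|h\|_{\lambda'}^2+\|(e,b)\|^2\big\}+\int_0^{t_1}\|h\|_{\sigma,\lambda'}^2\,dt\\
&\qquad\leq C\ep^{-4}\Big\{\|h(0)\|_\lambda^2+\|(e,b)(0)\|^2+\int_0^{t_1}\|S\|_{-,\lambda}^2\,dt\Big\}.
\end{aligned}
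\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. The weight.} Let
\[
\omega=\exp\Big(-\frac\lambda2e^{-At}|w|^2\Big),\qquad N_s=M_s+\ep^3\omega .
\]
We have $D\omega=\frac\lambda2e^{-At}(A|w|^2-2w\cdot Dw)\,\omega$ and $|Dw|\leq C\vb$. Fix $A$ so large that $A|w|^2-2w\cdot Dw\geq|w|^2-C$. Since $|DM|\leq C\vb^3M$, it follows that
\begin{equation}\label{DN}
DN\geq(c\vb^2-C)N-C\vb^3M .
\end{equation}
With $\lambda'=\frac\lambda4e^{-AT}$ we have
\begin{equation}\label{Ncomp}
c\,\ep^3e^{-\lambda|v|^2}\leq N\leq Ce^{-\lambda'|v|^2}.
\end{equation}
The weight $N$ is tempered, uniformly in $\ep$. In this proof we abbreviate $|\cdot|_{\sigma,N}$ and $|\cdot|_{-,N}$ to $|\cdot|_\sigma$ and $|\cdot|_-$. From $M/N\leq\ep^{-1/2}(M/\omega)^{1/6}$ and $\ep^3\omega\leq N$ we get
\begin{equation}\label{small}
\vb^4\frac MN\leq C\ep^{-1/2},\qquad|\ep^3\omega\chi|_N+|\ep^3\omega\chi|_\sigma\leq C_\chi\ep^{3/2}
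\end{equation}
for every polynomial $\chi$ in $v$.

Write $h=M\psi+g$, with $\psi$ as in \eqref{psi} and $g$ microscopic. The coefficients of $\psi$ are bounded by $C|h|_N$. Therefore $|h|_\sigma\leq|g|_\sigma+C|h|_N$. We shall use
\begin{equation}\label{test}
\frac hN=\psi+\frac gN-\frac{\ep^3\omega\psi}N,
\qquad\qquad\CE:=\|h\|_N^2+\|b\|^2+\ep\|e\|^2 .
\end{equation}
By \eqref{coef}, $E+v\times B=w\times H+\ep V$, where $V=V_0+w\times V_1$ with bounded $V_0(t,x)$ and $V_1(t,x)$. Also $F=M+\ep f$ with $|f|_*\leq C_0$. With $\tilde e=e+u\times b$, the equation for $h$ takes the form
\begin{equation}\label{heq}
Dh+\frac1\ep\CT h=\frac1{\ep\theta}\,\tilde e\cdot qwM-\frac qm\,e\cdot\nabla_vF^1+S_0+S,
\end{equation}
where
\[
S_0=-\frac qmV\cdot\nabla_vh-\frac qm(v\times b)\cdot\nabla_vF^1+Q(f,h)+Q(h,F^1).
\]

\emph{Step 2. The energy identity.} Pair \eqref{heq} with $\theta h/N$ and integrate in $x$. The transport term gives
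\[
\frac12\frac d{dt}\int\theta|h|_N^2\,dx+\frac12\iint\Big(\theta\frac{DN}N-D\theta\Big)\frac{h^2}N\,dv\,dx .
\]
By \eqref{small},
\[
\int\vb^3M\frac{h^2}{N^2}\,dv\leq C|h|_N^2+C\ep^{-1/2}|g|_\sigma^2 .
\]
In view of \eqref{DN} and $|D\theta|\leq C\vb$, the double integral is therefore at least
\[
c\|\vb h\|_N^2-C\CE-C\ep^{-1/2}\|g\|_\sigma^2 .
\]

Since $N$ depends on $v$ only through $|w|$, we have $\la\Omega h,h/N\ra=0$. Next, $Lh=Lg$ is microscopic. By \eqref{test}, \eqref{small} and Lemmas \ref{lem.Q} and \ref{lem.coer},
\[
\la Lh,h/N\ra\leq-c|g|_\sigma^2+C\ep^{3/2}|g|_\sigma|h|_N .
\]

Consider $S_0$. The field $V$ is divergence free in $v$, and $|V\cdot\nabla_v\ln N|\leq C\vb$ because $\nabla_vN$ is parallel to $w$. So the first term of $S_0$ contributes at most $C\|\vb h\|_N\|h\|_N$, after an integration by parts. The other terms contribute at most $C(\CE+\|g\|_\sigma^2)$, by Lemma \ref{lem.Q} and because $F^1$ is bounded in $\CC$ and $N\geq M$. The source $S$ contributes at most $C\|S\|_-\|h\|_\sigma$.

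We come to the singular coupling. Put $J=\la qw,h\ra$. By \eqref{small},
\[
\Big|\frac1\ep\,\tilde e\cdot\la qwM,h/N\ra-\frac1\ep\,\tilde e\cdot J\Big|\leq C\ep^{1/2}(|e|+|b|)\,|h|_N ,
\]
and the integral of the right side is $O(\CE)$. Maxwell's equations give
\[
\frac1\ep J=\nabla\times b-\ep\,\partial_te-\ep\,u\,\nabla\cdot e .
\]
Using also $\partial_tb=-\nabla\times e$, we find
\begin{align*}
\frac1\ep(\tilde e,J)={}&-\frac12\frac d{dt}\int\big\{|b|^2+\ep|e|^2+2\ep\,e\cdot(u\times b)\big\}\,dx+\ep\,(e,\partial_tu\times b)\\
&-\big(u,(\nabla\times b)\times b\big)-\ep\big(u,(\nabla\times e)\times e+e\,\nabla\cdot e\big).
\end{align*}
For any vector field $y$,
\[
(\nabla\times y)\times y+y\,\nabla\cdot y=\nabla\cdot\big(y\otimes y-\tfrac12|y|^2I\big).
\]
Since $\nabla\cdot b=0$, the last three terms are $O(\CE)$.

Only the term containing $e\cdot\nabla_vF^1$ is left. We insert \eqref{test}. The second and third parts of $h/N$ contribute at most $C\|e\|(\|g\|_\sigma+\ep^{3/2}\|h\|_N)$, where $\|e\|\leq\ep^{-1/2}\CE^{1/2}$. For the first part, \eqref{F1} gives
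\[
-\theta\,e\cdot\Big\la\frac qm\nabla_vF^1,\psi\Big\ra=\theta\,e\cdot\la qF^1,\beta+\zeta w\ra=\theta\zeta\,e\cdot\nabla\times H+O(\ep|e|\,|h|_N).
\]
Define
\[
\CE_0=\frac12\int\big\{\theta|h|_N^2+|b|^2+\ep|e|^2+2\ep\,e\cdot(u\times b)\big\}\,dx .
\]
For small $\ep$ we have $\CE_0\approx\CE$, and the estimates above yield
\begin{equation}\label{E0}
\frac{d\CE_0}{dt}+\frac c\ep\|g\|_\sigma^2\leq(\zeta,\theta\,e\cdot\nabla\times H)+C\big(\CE+\|S\|_-^2\big).
\end{equation}
The first term on the right is the Joule term. It is not bounded by $C\CE$.

\emph{Step 3. Damping of the temperature at high frequencies.} We denote by $r_1$ and $r_2$ any functions of $(t,x)$ with
\[
|r_1|\leq C|g|_\sigma,\qquad|r_2|\leq C\big(|h|_N+|g|_\sigma+|e|+|b|+|S|_-\big).
\]
Put $Y=\|g\|_\sigma+\ep^{1/2}(\CE^{1/2}+\|S\|_-)$, so that $\|r_1\|+\ep\|r_2\|\leq CY$. Let $\chi$ be a polynomial in $v$ whose coefficients are smooth in $(t,x)$. Pairing \eqref{heq} with $\chi$ and using \eqref{Ompsi}, we obtain
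\begin{equation}\label{mom}
\partial_t\la\chi,h\ra+\nabla\cdot\la v\chi,h\ra=\frac1\ep\la\chi,qwM\ra\cdot\Big(\frac{\tilde e}\theta+\beta\times H\Big)+\frac{r_1}\ep+r_2 .
\end{equation}
We apply this to the five moments
\begin{gather*}
\zeta=\frac{\la m|w|^2-3\theta,h\ra}{3n\theta^2},\qquad\beta=\frac{\la mw,h\ra}{\rho\theta},\qquad\varpi=\frac{\la m|w|^2,h\ra}{3\rho\theta},\\
\Xi=\frac{\la(m|w|^2-5\theta)w,h\ra}{5\theta^3\sum_sn_s/m_s},\qquad\Pi=\frac{\la m(w\otimes w-\frac13|w|^2I),h\ra}{n\theta^2}.
\end{gather*}
The first two are the coefficients in \eqref{psi}. In all five cases $\la\chi,qwM\ra=0$. For $\beta$ this is neutrality, for $\Xi$ it follows from $\int|w|^2(m_s|w|^2-5\theta)M_s\,dv=0$, and in the other cases it follows from parity. The moments $\Xi$ and $\Pi$ vanish on $M\psi$, so they are of type $r_1$. Computing the Gaussian integrals $\la w\chi,M\psi\ra$, we arrive at
\begin{equation}\label{five}
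\begin{gathered}
\partial_t\zeta+\nabla\cdot(u\zeta+a_1\beta)=r,\qquad\partial_t\varpi+\nabla\cdot(u\varpi+a_2\beta)=r,\\
\partial_t\beta+\nabla\cdot(u\otimes\beta)+\nabla\varpi=r,\qquad\partial_t\Xi+\nabla\zeta=r,\\
\partial_t\Pi+\nabla\beta+(\nabla\beta)^{\mathsf T}-\tfrac23(\nabla\cdot\beta)I=r .
\end{gathered}
\end{equation}
Here $a_1,a_2$ are smooth functions, and each $r$ has the form $\nabla\cdot r_1+\ep^{-1}r_1+r_2$.

Let $\Lambda=(1-\ep^2\Delta_x)^{-1}$ and $P=\ep\nabla\Lambda$, and define
\[
Z_y^2=(y,(1-\Lambda)y)=\min_{y'}\big\{\|y-y'\|^2+\ep^2\|\nabla y'\|^2\big\}.
\]
The minimum is attained at $y'=\Lambda y$. The second formula shows that $Z_{ay}\leq CZ_y+C\ep\|y\|$ for smooth $a$. By Plancherel's theorem,
\[
\|Py\|+\ep\|\nabla Py\|+\|(1-\Lambda)y\|\leq CZ_y,\qquad Z_y\leq\|y\|,\qquad\ep(\nabla y,Py)=Z_y^2 .
\]
In the same way we obtain, componentwise,
\[
\ep|(r,Py)|\leq CYZ_y,\qquad\ep|(\partial_{x_j}(ay_1),Py)|\leq C(Z_{y_1}+\ep\|y_1\|)Z_y ,
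\]
and
\[
\ep\big(\nabla\beta+(\nabla\beta)^{\mathsf T}-\tfrac23(\nabla\cdot\beta)I,\,P\beta\big)\geq Z_\beta^2 .
\]
The components of $P$ are skew-adjoint. Also $Z_\Xi+Z_\Pi+\ep\|(\zeta,\beta,\varpi)\|\leq CY$. Hence \eqref{five} gives
\begin{align*}
\ep\frac d{dt}(\Xi,P\zeta)&\leq-Z_\zeta^2+CY(Y+Z_\zeta+Z_\beta),\\
\ep\frac d{dt}(\Pi,P\beta)&\leq-Z_\beta^2+CY(Y+Z_\beta+Z_\varpi),\\
\ep\frac d{dt}(\beta,P\varpi)&\leq-Z_\varpi^2+C(Y+Z_\beta)(Y+Z_\beta+Z_\varpi).
\end{align*}
For a small fixed $\eta_1>0$, set $\mathcal K=(\Xi,P\zeta)+(\Pi,P\beta)+\eta_1(\beta,P\varpi)$. Young's inequality yields
\begin{equation}\label{K}
|\mathcal K|\leq C\CE,\qquad\frac{d\mathcal K}{dt}+\frac1{2\ep}Z_\zeta^2\leq\frac C\ep Y^2 .
\end{equation}

\emph{Step 4. The Joule term.} Split $\zeta=(1-\Lambda)\zeta+\Lambda\zeta$. The first part satisfies
\begin{equation}\label{Jhi}
|((1-\Lambda)\zeta,\theta\,e\cdot\nabla\times H)|\leq C\ep^{-1/2}Z_\zeta\,\CE^{1/2}.
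\end{equation}
For the second part, take $\chi=qw$ in \eqref{mom}. With $\kappa=\sum_sq_s^2n_s/m_s>0$, this gives
\[
\kappa e=\ep\,\partial_tJ+\ep\,\nabla\cdot\la v\otimes qw,h\ra+r_3,\qquad\|r_3\|\leq C(\CE^{1/2}+Y).
\]
Let $K=\kappa^{-1}\theta\,\nabla\times H$ and $\mathcal J=\ep(J,K\Lambda\zeta)$. Then $|\mathcal J|\leq C\ep\CE$, and
\begin{align*}
(\Lambda\zeta,\theta\,e\cdot\nabla\times H)={}&\frac{d\mathcal J}{dt}-\ep\big(J,\partial_t(K\Lambda\zeta)\big)\\
&-\ep\big(\la v\otimes qw,h\ra,\nabla(K\Lambda\zeta)\big)+(r_3,K\Lambda\zeta).
\end{align*}
The operator $\ep\nabla\Lambda$ is bounded on $L^2$, uniformly in $\ep$. By the first equation in \eqref{five}, it follows that $\ep\|\Lambda\partial_t\zeta\|\leq C(\CE^{1/2}+Y)$. Therefore
\begin{equation}\label{Jlo}
(\Lambda\zeta,\theta\,e\cdot\nabla\times H)\leq\frac{d\mathcal J}{dt}+C(\CE+Y^2).
\end{equation}

\emph{Step 5. Conclusion.} Add $\eta$ times \eqref{K} to \eqref{E0}, and insert \eqref{Jhi} and \eqref{Jlo}. Note that
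\[
\ep^{-1}Y^2\leq C\big(\ep^{-1}\|g\|_\sigma^2+\CE+\|S\|_-^2\big).
\]
Choose $\eta$ small, and then $\ep$ small. The right side of \eqref{Jhi} is at most $\frac\eta{2\ep}Z_\zeta^2+C_\eta\CE$. The functional $\CE_1=\CE_0+\eta\mathcal K-\mathcal J$ is equivalent to $\CE$, and
\[
\frac{d\CE_1}{dt}+\frac c\ep\|g\|_\sigma^2\leq C\big(\CE_1+\|S\|_-^2\big).
\]
Gronwall's inequality gives
\[
\sup_{[0,t_1]}\CE+\int_0^{t_1}\|h\|_\sigma^2\,dt\leq C\Big(\CE(0)+\int_0^{t_1}\|S\|_-^2\,dt\Big).
\]
We pass to the norms in \eqref{lin} by \eqref{Ncomp}, at the cost of a factor $\ep^{-3}$. One more factor $\ep^{-1}$ comes from $\|e\|^2\leq\ep^{-1}\CE$.
\end{proof}

\subsection{High order energy estimates}\label{sec3.2}
Now $(h,e,b)$ is the remainder in \eqref{rem}, with data satisfying \eqref{data}. Group the derivatives $\partial^\alpha$ in $(x,v)$ of order $|\alpha|\leq5$ according to their order and their number of velocity derivatives. There are $21$ groups $\Gamma_1,\dots,\Gamma_{21}$. We list them by increasing order and, for equal order, by increasing number of velocity derivatives. In the notation of Proposition \ref{prop.lin}, set $\lambda_0=\lambda_*$ and $\lambda_i=(\lambda_{i-1}/2)'$. Define
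\begin{align*}
\mathcal N_i(t)&=\sum_{\alpha\in\Gamma_i}\big\{\|\partial^\alpha h\|_{\lambda_i}^2+\|\partial^\alpha(e,b)\|^2\big\},\\
X_i&=\sup_{[0,t_1]}\mathcal N_i+\sum_{\alpha\in\Gamma_i}\int_0^{t_1}\|\partial^\alpha h\|_{\sigma,\lambda_i}^2\,dt,\qquad\bar X_i=\ep^{2\ell}+\sum_{j<i}X_j .
\end{align*}
We make the a priori assumption
\begin{equation}\label{boot}
\sum_{i=1}^{21}\mathcal N_i(t)\leq\ep^4\qquad\text{on }[0,t_1].
\end{equation}
By Sobolev's inequality and Proposition \ref{prop.app}, it implies \eqref{coef} for small $\ep$, with $C_0$ depending only on the approximate solution. It also implies that $|\partial^\alpha F|_*+|\partial^\alpha(E,B)|$ is bounded in $L^\infty_{t,x}$ for $|\alpha|\leq3$, and in $L^\infty_tL^2_x$ for $|\alpha|\leq5$. Our aim is to prove that
\begin{equation}\label{ind}
X_i\leq C\ep^{-6}\bar X_i,\qquad1\leq i\leq21 .
\end{equation}

Let $\alpha\in\Gamma_i$. The operator $Q$ commutes with translations in $v$, so the Leibniz rule applies to velocity derivatives as well. Differentiating \eqref{rem} gives
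\begin{equation}\label{deq}
\mathbb L(\partial^\alpha h,\partial^\alpha e,\partial^\alpha b)=S_\alpha .
\end{equation}
The source is a linear combination of the following terms, in which $\alpha'+\alpha''=\alpha$ and $\alpha'\neq0$:
\begin{itemize}
\item[(i)] $\ep^\ell\partial^\alpha\mathcal R$, and the terms obtained from $\partial^\alpha h$ by changing one velocity derivative into a space derivative;
\item[(ii)] $\ep^{-1}Q(\partial^{\alpha''}h,\partial^{\alpha'}F^a)$, and $\ep^{-1}$ times derivatives of $(e,b)$ of order less than $|\alpha|$, multiplied by functions bounded in $\CC$;
\item[(iii)] $\ep^{-1}Q(\partial^{\alpha'}F,\partial^{\alpha''}h)$ and $\ep^{-1}\frac qm\,\partial^{\alpha'}(E+v\times B)\cdot\nabla_v\partial^{\alpha''}h$.
\end{itemize}
We claim that
\begin{equation}\label{Sal}
\int_0^{t_1}\|S_\alpha\|_{-,\lambda_{i-1}/2}^2\,dt\leq C\ep^{-2}\bar X_i .
\end{equation}
The terms (i) and (ii) contain only derivatives from earlier groups, and they are bounded by \eqref{gap} and Lemma \ref{lem.Q}. By the same two estimates, the norm $|\cdot|_{-,\lambda_{i-1}/2}$ of each term in (iii) is at most
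\[
\frac C\ep\sum_{|\gamma|\leq|\alpha'|}\big(|\partial^\gamma F|_*+|\partial^\gamma(E,B)|\big)\,|\partial^{\alpha''}h|_{\sigma,\lambda_{i-1}}.
\]
If $|\alpha'|\leq3$, the sum is bounded, and $\alpha''$ belongs to an earlier group. If $|\alpha'|\geq4$, the sum is bounded in $L^\infty_tL^2_x$ and $|\alpha''|\leq1$. We then put the last factor in $L^2_tL^\infty_x$. By Sobolev's inequality this uses derivatives of order at most $3<|\alpha|$, which again belong to earlier groups. This proves \eqref{Sal}.

If $\Gamma_i$ consists of space derivatives, then $\partial^\alpha(h,e,b)$ solves \eqref{Max}. Proposition \ref{prop.lin} with $\lambda=\lambda_{i-1}/2$, together with \eqref{data} and \eqref{Sal}, gives \eqref{ind}.

\subsection{Weighted estimates on velocity derivatives}
Suppose now that $\partial^\alpha=\partial_{v_j}\partial^\gamma$, so that $\partial^\alpha(e,b)=0$. Pair \eqref{deq} with $e^{\lambda_i|v|^2}\partial^\alpha h$ and integrate in $x$. In the Lorentz term we integrate by parts and use $v\cdot(v\times B)=0$. For the collision terms we use both parts of Lemma \ref{lem.Q}. Part (b) applies because $F\geq0$ and \eqref{coef} holds. The result is
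\[
\frac d{dt}\|\partial^\alpha h\|_{\lambda_i}^2+\frac c\ep\|\partial^\alpha h\|_{\sigma,\lambda_i}^2\leq\frac C\ep\|\vb\partial^\alpha h\|_{\lambda_i}^2+C\ep\|S_\alpha\|_{-,\lambda_i}^2 .
\]
By \eqref{gap}, $\|\vb\partial^\alpha h\|_{\lambda_i}\leq C\|\partial^\gamma h\|_{\sigma,\lambda_{i-1}}$, and $\gamma$ belongs to an earlier group. Integrating in time and using \eqref{Sal}, we get $X_i\leq C\ep^{-1}\bar X_i$. Thus \eqref{ind} holds for all $i$. By induction on $i$,
\begin{equation}\label{final}
\sum_{i=1}^{21}X_i\leq C\ep^{2\ell-126}.
\end{equation}

\section{Stability and convergence rate}\label{sec.4}

\begin{proof}[Proof of Theorem \ref{thm}]
We first exhibit admissible data. Let $\widetilde M$ be the Maxwellian with parameters $(n_s,u,2\theta)$ at $t=0$. It carries no charge, and $M_s^{1/2}\leq C\widetilde M_s$. Take
\[
F_{\rm in}=F^a(0)+\ep^{\ell+1}\widetilde M,\qquad(E_{\rm in},B_{\rm in})=(E^a,B^a)(0).
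\]
The divergence constraints hold, and for small $\ep$ so do \eqref{data} and the positivity of the densities. To check the sign, note that $F^a_s\geq M_s-C_p\ep M_s^p$ for every $p<1$. Where the right side is negative we have $M_s^{1-p}<C_p\ep$. There,
\[
C_p\ep M_s^p\leq C_p'\,\ep^{1+\frac{p-1/2}{1-p}}\,\widetilde M_s\leq\ep^{\ell+1}\widetilde M_s,
\]
provided that $p$ is close to $1$ and $\ep$ is small. Hence $F_{\rm in}\geq0$.

Now take any admissible data satisfying \eqref{data}. Lemma \ref{lem.loc} gives a unique maximal solution. The inequality \eqref{boot} is strict at $t=0$, and its left side is continuous in time. On any interval $[0,t_1]\subset[0,T]$ on which it holds, \eqref{final} and $\ell\geq66$ improve it to
\[
\sum_i\mathcal N_i\leq C\ep^6\leq\tfrac12\ep^4 .
\]
So \eqref{boot} holds as long as the solution exists in $[0,T]$. It bounds $\|F\|_{5,\lambda_{21}}$ and $\|(E,B)\|_{H^5}$ from above, and the densities from below. By Lemma \ref{lem.loc} the solution extends to $[0,T]$. Estimate \eqref{stab} is then \eqref{final}. This proves (a).

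Sobolev's inequality in $(x,v)$ gives $|h|\leq C\ep^3e^{-c|v|^2}$, after decreasing $c$, and $|(e,b)|\leq C\ep^3$. Together with Proposition \ref{prop.app}, this proves (b).

The first two bounds in \eqref{Ohm} follow from Maxwell's equations for $(F^a,E^a,B^a)$ and the bound on $h$. For the third, recall that $G_1$ is microscopic. Hence
\[
u^\ep=u+\ep u_1+O(\ep^2),\qquad B=H+\ep B_1+O(\ep^2),
\]
while by construction
\[
E=-u\times H+\ep\big(\hat E_1-u_1\times H-u\times B_1\big)+O(\ep^2).
\]
Therefore $E+u^\ep\times B=\ep\hat E_1+O(\ep^2)$, which proves (c).
\end{proof}

\section{Appendix}\label{sec.5}

We begin with bounds on the collision operator. They are versions, for general tempered weights, of estimates in \cite{G1}.

\begin{lemma}\label{lem.Q}
Let $N$ be tempered.
\begin{itemize}
\item[(a)] $|Q(f,g)|_{-,N}\leq C|f|_*|g|_{\sigma,N}$.
\item[(b)] If $f\geq0$, $|f|_*\leq K_0$ and $\int f_s\,dv\geq1/K_0$ for all $s$, then
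\[
\la Q(f,g),g/N\ra\leq-c|g|_{\sigma,N}^2+C|g|_N^2,
\]
with constants depending also on $K_0$.
\end{itemize}
\end{lemma}

\begin{proof}
We omit the species indices. We have
\[
\sa[f]\xi\cdot\xi=\int\frac{|\xi\times(v-v_*)|^2}{|v-v_*|^3}f(v_*)\,dv_* .
\]
If $|v-v_*|\geq\vb/2$, the kernel is at most $C\la v_*\ra^2[\xi]^2$. Otherwise $\la v_*\ra\geq\vb/2$, and the kernel is at most $C|v-v_*|^{-1}\la v_*\ra^3[\xi]^2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{aup}
|\sa[f]\xi\cdot\xi'|\leq C|f|_*[\xi][\xi'].
\end{equation}
Splitting the kernel of $\sd$ at $|z|=1$ gives $|\sd[f]|\leq C|f|_*\vb^{-2}+d_1$. Here $\|\vb^3d_1\|_{L^4}\leq C|f|_*$ by Young's inequality, since $|z|^{-2}$ is locally in $L^{4/3}$. The function $\tilde g=\vb^{-3/2}N^{-1/2}g$ satisfies $\|\nabla_v\tilde g\|_{L^2}\leq C|g|_{\sigma,N}$. Use $|\nabla_v\varphi|\leq\vb^{3/2}[\nabla_v\varphi]$ and $\|\tilde g\|_{L^4}\leq C\|\tilde g\|_{L^2}^{1/4}\|\nabla_v\tilde g\|_{L^2}^{3/4}$ to obtain
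\begin{equation}\label{dup}
\int|\sd[f]|\,|g|\,|\nabla_v\varphi|\,dv\leq C|f|_*\,|\vb^{-1/2}g|_N^{1/4}\,|g|_{\sigma,N}^{3/4}\,I_N(\varphi)^{1/2}.
\end{equation}
After an integration by parts in \eqref{Q}, part (a) follows from \eqref{aup} and \eqref{dup}.

Under the assumptions of (b), a fixed ball $\{|v_*|\leq R\}$ carries at least half of the mass of $f$, and sets of small measure carry little mass. If $|\xi'|^2+|\xi|^2=1$, the set $\{|v_*|\leq R:|\xi'-\xi\times v_*|\leq\eta\}$ is empty or lies in a tube of radius $C\eta$, for small $\eta$. By homogeneity,
\[
\int_{|v_*|\leq R}|\xi'-\xi\times v_*|^2f(v_*)\,dv_*\geq c(|\xi'|^2+|\xi|^2)\qquad\text{for all }\xi,\xi'.
\]
Taking $\xi'=\xi\times v$ gives
\begin{equation}\label{alow}
\sa[f]\xi\cdot\xi\geq c[\xi]^2 .
\end{equation}
Since $\nabla_v(g/N)=(\nabla_vg-g\nabla_v\ln N)/N$, estimates \eqref{aup}, \eqref{dup} and \eqref{alow} imply
\[
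\la Q(f,g),g/N\ra\leq-c|g|_{\sigma,N}^2+C|g|_N^2+C|g|_N|g|_{\sigma,N}+C|g|_N^{1/4}|g|_{\sigma,N}^{7/4}.
\]
Young's inequality proves (b).
\end{proof}

Because $\phi(z)z=0$, we have $\sd[M_r]=-\frac{m_r}\theta\sa[M_r]w$. Hence
\[
Q(M,g)_s=\nabla_v\cdot\Big\{\sa_s\Big(\nabla_vg_s+\frac{m_s}\theta wg_s\Big)\Big\},\qquad\sa_s=\sum_r\frac{q_s^2q_r^2}{m_s^2}\sa[M_r].
\]
Since $\nabla_v\cdot\sd[f]=-8\pi f$, the function $\nabla_v\cdot(\sa_sw)$ has Gaussian decay. Let $\omega=e^{-\nu|w|^2}$ with $0<\nu<m_s/(2\theta)$. By \eqref{alow}, there is $R$ such that
\begin{equation}\label{super}
Q(M,\omega)_s=\Big(\frac{m_s}\theta-2\nu\Big)\big\{\nabla_v\cdot(\sa_sw)-2\nu\,\sa_sw\cdot w\big\}\omega\leq-c\vb^{-1}\omega\quad\text{for }|v|\geq R .
\end{equation}

The one external estimate that we need on collisions is the coercivity of the linearized Landau operator for a single species, \cite[Lemma 5]{G1}, with the norm identified in \cite[Lemma 5]{SG}. After an affine change of variables it states that, for a single Maxwellian $\mu$ with parameters in a compact set,
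\begin{equation}\label{Guo}
\iint\phi(v-v_*)\xi\cdot\xi\,\mu(v)\mu(v_*)\,dv\,dv_*\geq c\min_{\psi\in\operatorname{span}\{1,v,|v|^2\}}I_\mu(\varphi-\psi),
\end{equation}
where $\xi=\nabla\varphi(v)-\nabla\varphi(v_*)$. The passage to several species below follows the idea of \cite{GZ}.

\begin{lemma}\label{lem.coer}
Let $N_s=M_s+\delta\omega$, where $\omega=e^{-\nu|w|^2}$ and $\nu$ lies in a compact subset of $(0,\lambda_*]$. There are $c,\delta_0>0$ such that, for $0\leq\delta\leq\delta_0$ and every microscopic $g$,
\[
\la Lg,g/N\ra\leq-c|g|_{\sigma,N}^2 .
\]
\end{lemma}

\begin{proof}
Put $\mathcal D(\varphi)=-\la L(M\varphi),\varphi\ra$. Symmetrization gives
\[
\mathcal D(\varphi)=\frac12\sum_{s,r}q_s^2q_r^2\iint\phi(v-v_*)\xi_{sr}\cdot\xi_{sr}\,M_s(v)M_r(v_*)\,dv\,dv_*,
\]
with $\xi_{sr}=\nabla\varphi_s(v)/m_s-\nabla\varphi_r(v_*)/m_r$. Apply \eqref{Guo} to the terms with $r=s$. We obtain $\varphi=\varphi'+\psi'$, with each $\psi_s'$ in the span of $1,v,|v|^2$ and with $I_M(\varphi')\leq C\mathcal D(\varphi)$. Since $\mathcal D\leq CI_M$ by \eqref{aup}, also $\mathcal D(\psi')\leq C\mathcal D(\varphi)$.

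Write $\nabla\psi_s'/m_s=y_s+t_sv$. If $\mathcal D(\psi')=0$, then $(v-v_*)\times(y_s-y_r+(t_s-t_r)v)=0$ for all $v,v_*$. This forces $y_s=y_r$ and $t_s=t_r$, that is, $\psi'\in\CI$. The functions $\psi'$ form a finite-dimensional space and the parameters of $M$ stay in a compact set. Therefore $\mathcal D(\varphi)\geq c\min_{\psi\in\CI}I_M(\varphi-\psi)$. If $\psi^1,\psi^2,\dots$ is a fixed basis of $\CI$, it follows that
\begin{equation}\label{coerM}
\mathcal D(\varphi)\geq cI_M(\varphi)-C\sum_j\la M\varphi,\psi^j\ra^2 .
\end{equation}

Now let $\varphi=g/N$, and write $I_1=I_M(\varphi)$ and $I_2=I_{\delta\omega}(\varphi)$. Then $I_1+I_2\approx|g|_{\sigma,N}^2$ and $|\delta\omega\varphi|_*^2\leq C\delta I_2$. We have
\[
\la Lg,\varphi\ra=-\mathcal D(\varphi)+\la Q(M,\delta\omega\varphi),\varphi\ra+\la Q(\delta\omega\varphi,M),\varphi\ra .
\]
Since $g$ is microscopic, $\la M\varphi,\psi^j\ra=-\la\delta\omega\varphi,\psi^j\ra$. By \eqref{coerM}, the first term is at most $-cI_1+C\delta I_2$. The second term equals
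\[
\sum_s\int\Big\{-\delta\omega\,\sa_s\nabla\varphi_s\cdot\nabla\varphi_s+\frac\delta2Q(M,\omega)_s\varphi_s^2\Big\}\,dv .
\]
It is at most $-cI_2+C\delta I_1$, by \eqref{alow}, \eqref{super} and the bound $\omega\leq CM_s$ on $\{|v|\leq R\}$. The third term is at most $C(\delta I_1I_2)^{1/2}$, by Lemma \ref{lem.Q}(a) with the weight $M$. The lemma follows for small $\delta$.
\end{proof}

Next we solve the linear problem in velocity that was used in the expansion.

\begin{lemma}\label{lem.cell}
Let $f\in\CC$, and prescribe the moments against $\CX$ as smooth functions of $(t,x)$. There is a unique $G\in\CC$ that has these moments and satisfies $\CT G-f\in M\CX$.
\end{lemma}

\begin{proof}
After subtracting an element of $M\CX$ from $G$, we may assume that the moments vanish. Fix $(t,x)$. If $G=M\varphi$ is orthogonal to $\CX$, then \eqref{coerM} and the skew-symmetry of $\Omega$ give
\[
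\la\CT G,\varphi\ra\geq cI_M(\varphi).
\]
This proves uniqueness. It also shows that the Galerkin problems, posed on polynomials $\varphi$ of bounded degree with $M\varphi$ orthogonal to $\CX$, have solutions that are bounded in $I_M$. A weak limit $G$ satisfies $\CT G=f+M\chi$ against all polynomials, for some $\chi\in\CX$. Polynomials are dense in $H^1(\vb^3M_s\,dv)$, so the equation holds in the sense of distributions.

Write the equation as
\[
\mathcal AG:=\Omega G-Q(M,G)=f+M\chi+Q(G,M).
\]
On each component, $\mathcal A$ is a scalar elliptic operator. Its coefficients, their derivatives and the inverse of its ellipticity constant grow at most polynomially. The term $Q(G,M)_s$ is a sum of derivatives of $M_s$, multiplied by $\sa[G_r]$, $\sd[G_r]$ or $G_r$. We know that $|G|_{\sigma,M}<\infty$. Interior $H^k$ estimates on unit balls and induction on $k$ then show that $G$ is smooth and that all derivatives of $G_s$ are $O(M_s^{1/3})$. In particular $(\mathcal AG)_s=O(M_s^{p})$ for every $p<1$.

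For $0<p<1$ we have $\Omega M^p=0$. By \eqref{super}, $\mathcal AM^p\geq c\vb^{-1}M^p$ outside a large ball. For large $C$ and any $\eta>0$, the functions
\[
y=CM_s^p+\eta M_s^{1/4}\pm G_s
\]
are thus supersolutions outside that ball. They are nonnegative on its boundary and near infinity. Since $M_s^{1/4}$ is a strict supersolution, $y/M_s^{1/4}$ has no negative minimum. Letting $\eta\to0$ gives $|G_s|\leq CM_s^p$. Interpolation on unit balls extends this bound to all velocity derivatives, for every $p<1$.

These bounds depend on finitely many seminorms of $f$, and they are locally uniform in the parameters. In the variable $w/\sqrt\theta$, the pair $(G,\chi)$ belongs to a fixed Fr\'echet space, and the linear system for it depends smoothly on $(n_s,\theta,H)$. The resolvent identity therefore gives smooth dependence on $(t,x)$. Hence $G\in\CC$.
\end{proof}

The last lemma is local existence for fixed $\ep$. Its proof follows the usual scheme, cf.~\cite{HST}.

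\begin{lemma}\label{lem.loc}
Fix $\ep>0$, $\lambda\in(0,2\lambda_*)$ and $K_0\geq1$. There is $t_*>0$ such that all admissible data with
\[
\|F\|_{5,\lambda}+\|(E,B)\|_{H^5}\leq K_0,\qquad\int F_s\,dv\geq1/K_0
\]
generate a unique solution on $[0,t_*]$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $\ep$. Suppose that $(f,\tilde E,\tilde B)$ is given, with $f\geq0$ and with densities bounded below. Let $F$ solve
\[
DF+\frac q{\ep m}(\tilde E+v\times\tilde B)\cdot\nabla_vF=\frac1\ep Q(f,F),
\]
and let $(E,B)$ solve the two evolution equations in \eqref{Max} with the current of $F$. The equation for each $F_s$ is a linear kinetic Fokker--Planck equation. To solve it, add a small multiple of $\Delta_{x,v}$, and cut off the unbounded coefficients radially in $v$. The regularized equation is uniformly parabolic and preserves nonnegativity. The estimates below are uniform in the regularization, which can therefore be removed.

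We use the weight $e^{(\nu-\kappa t)|v|^2}$, with $\nu<2\lambda_*$ and $\kappa>0$. Its time derivative supplies the good term $\kappa\||v|\partial^\alpha F\|^2$. This term absorbs the factor $\vb$ in the Lorentz force and in its commutators. Lemma \ref{lem.Q}(b) controls $Q(f,\partial^\alpha F)$. By Lemma \ref{lem.Q}(a), the collisional commutators are bounded in the dual norm by
\[
C|\partial^{\alpha'}f|_*|\partial^{\alpha''}F|_{\sigma,\nu-\kappa t},\qquad\alpha'\neq0 .
\]
This involves at most $|\alpha|$ derivatives of $F$, and only polynomial weights on $f$.

Let $W_k=\|F\|_{k,\nu-\kappa t}^2+\|(E,B)\|_{H^k}^2$. Let $\widetilde W_k$ be the corresponding quantity for the given triple, with any fixed positive exponent. We put the factor with fewer derivatives in $L^\infty_x$ and obtain
\[
W_5'\leq CW_5,\qquad W_k'\leq C_k(W_k+\widetilde W_k)\quad(k>5).
\]
Here $C$ depends on $\nu$, $\kappa$, $\widetilde W_5$ and the lower bound for the densities of $f$. The constant $C_k$ depends in addition on $W_{k-1}$ and $\widetilde W_{k-1}$. Moreover, $|\partial_t\int F_s\,dv|\leq CW_5^{1/2}$.

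Iterate this construction, starting from the data regarded as constant in time. The choice $\nu=\lambda$, $\kappa=\lambda/2$ gives uniform bounds on $W_5$, and lower bounds on the densities, on an interval $[0,t_*]$ depending only on $\ep$, $\lambda$ and $K_0$. On this interval the inequalities above are linear at each order. By induction on $k$, the iterates are bounded for all $k$, all $\nu<2\lambda_*$ and all small $\kappa$.

The same energy estimate without derivatives, applied to the difference of two iterates, shows that the iterates converge. Applied to two solutions, it shows uniqueness. The limit is nonnegative, and it satisfies the divergence constraints by conservation of charge.
\end{proof}

\end{document}
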